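# Nearly Linear Time Equilibrium Computation for Extensive-Form Games via Coupled Distance-Generating Functions

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask how much the size of a zero-sum extensive-form game must slow down the computation of a Nash equilibrium. Known methods with a $T^{-1}$ rate traverse the game tree at every iteration, and their iteration bounds carry a factor that can be as large as the tree itself. We remove this factor. For every two-player zero-sum game with perfect recall, $N$ nodes, $n$ sequences and payoffs in $[-1,1]$, our randomized algorithm computes an $\epsilon$-Nash equilibrium in expected time $\tilde O(N+\sqrt{Nn}/\epsilon)$. This is at most the cost of $\tilde O(1/\epsilon)$ traversals, with no dependence on the depth of the game or on any condition number. The algorithm is a variance-reduced form of optimistic mirror descent. It uses a dilated entropy in which each player's weights are chosen to absorb the sampling variance of the other player. We also prove that no method that sees the payoffs only through gradients can make do with so few traversals. Any such method, including CFR$^+$ and optimistic mirror descent with any distance-generating function, needs $N^{\Omega(1/\log\log N)}$ iterations even for constant accuracy.

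## 1 Introduction

Extensive-form games (EFGs) are the standard model of sequential decision making under hidden information. Progress on large zero-sum EFGs, most visibly in poker (Bowling et al., 2015; Brown & Sandholm, 2018), has rested on iterative equilibrium solvers. The most widely used are counterfactual regret minimization (CFR) and its variant CFR$^+$ (Zinkevich et al., 2007; Tammelin et al., 2015), whose error bounds decay as $T^{-1/2}$ after $T$ traversals of the game tree.

First-order methods improve this to $T^{-1}$ once they are given a *distance-generating function* (DGF) for the strategy spaces. Hoda et al. (2010) introduced dilated DGFs for this purpose. Farina, Kroer & Sandholm (2019), the starting point of this paper, combined them with optimistic regret minimization. They found the resulting methods very fast in shallow games but slower than CFR$^+$ in deeper ones, and left open how to exploit the $T^{-1}$ rate there.

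On the theoretical side, the obstacle is the factor that multiplies $T^{-1}$. It has been reduced several times (Kroer et al., 2020; Farina et al., 2021, 2022). The best general bound is $O(\log V)$, where $V$ is the number of reduced pure strategies. Fan et al. (2024) showed that no DGF has a substantially better ratio of diameter to strong convexity; see also Soleymani et al. (2026). In a game with $N$ nodes and $n$ sequences, $\log V$ can be of order $n$, and $n$ can be of order $N$. The resulting bound on the running time is then $N^2/\epsilon$.

Sampling gives a better dependence on size at a slower rate. Monte Carlo methods (Lanctot et al., 2009; Farina et al., 2020; Bai et al., 2022) now need only $\tilde O(Dn/\epsilon^2)$ plays of a game of depth $D$ (Fiegel et al., 2023). Baselines (Schmid et al., 2019) and block-coordinate updates (Chakrabarti et al., 2023) help in practice. To our knowledge, however, nearly linear dependence on size has been combined with a $1/\epsilon$ rate only for special classes, such as matrix games and box–simplex games.

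We obtain this combination for every zero-sum EFG with perfect recall (Theorem 2). Below, $\tilde O$ hides a fixed power of $\log(N/\epsilon)$ and nothing else.

| Method | Cost of reaching gap $\epsilon$ | Games |
|---|---|---|
| Optimistic methods with dilated entropy (Farina et al., 2022; Fan et al., 2024) | $O(N\log V/\epsilon)$, up to $Nn/\epsilon$ | all |
| Balanced FTRL (Fiegel et al., 2023) | $\tilde O(Dn/\epsilon^2)$ plays | all |
| Area convexity (Sherman, 2017) | $\tilde O(N/\epsilon)$ | box–simplex |
| Variance reduction (Carmon et al., 2019) | $\tilde O(N+\sqrt{Nn}/\epsilon)$ | matrix |
| **This paper** | $\tilde O(N+\sqrt{Nn}/\epsilon)$ | **all** |

We also show that no choice of DGF could have achieved this with full gradients. Every algorithm that accesses the payoffs only through gradients needs $N^{\Omega(1/\log\log N)}$ of them to reach a constant gap (Theorem 3). This is unconditional. It separates EFGs from matrix games, where $\tilde O(\epsilon^{-2/3})$ gradients suffice (Karmarkar et al., 2026).

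The main difficulty in the upper bound is to find a DGF that has polylogarithmic range and is still curved enough to absorb sampling noise. Balanced weights (Bai et al., 2022; Fiegel et al., 2023) have small range, but they are built from one player's decision problem alone. We add to the weight of each sequence its reach under chance and the *opponent's* balanced strategy. This changes the range bound only by a constant factor, and it supplies the curvature needed to cancel the opponent's variance. We then remove the dependence on depth by smoothing a rebalanced version of backward induction, and we implement each iteration in polylogarithmic amortized time.

Several tools come from earlier work. Variance reduction for games in local norms is due to Carmon et al. (2019). Randomly refreshed anchors and averaging in the dual space appear in Alacaoglu & Malitsky (2022). Liu et al. (2023) use a small regularization to make the last iterate converge in EFGs. Sidford & Tian (2018) and Carmon et al. (2020) maintain exponential weights on a simplex by polynomial approximation. The rebalancing is tree contraction (Brent, 1974; Miller & Reif, 1985). The games in our lower bound adapt the refereed games of Feige & Kilian (1997).

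## 2 Optimistic Mirror Descent and Saddle Points

Consider the problem $\min_{x\in\mathcal X}\max_{y\in\mathcal Y}x^\top Ay$ over two polytopes. Write $\mathcal Z=\mathcal X\times\mathcal Y$, and for $z=(x,y)$ define
$$F(z)=(Ay,\,-A^\top x),\qquad B(\theta)=\max_{z\in\mathcal Z}\langle\theta,z\rangle .$$
We call $F(z)$ the *gradient* at $z$. It is skew-symmetric: $\langle F(z),z'\rangle=-\langle F(z'),z\rangle$. The saddle-point gap is therefore
$$\operatorname{gap}(z)=\max_{y'\in\mathcal Y}x^\top Ay'-\min_{x'\in\mathcal X}x'^\top Ay=B(-F(z))=\max_{z'\in\mathcal Z}\langle F(z'),z\rangle. \tag{1}$$
A profile with gap at most $\epsilon$ is an $\epsilon$-Nash equilibrium.

We describe a DGF through its convex conjugate $S$. For entropy-like DGFs, optimistic mirror descent (Rakhlin & Sridharan, 2013) keeps a dual vector $\theta$. Given a prediction $m$ of the next gradient, it performs
$$\vartheta=\theta-\eta m,\qquad z=\nabla S(\vartheta),\qquad \theta\leftarrow\vartheta-\eta\,(F(z)-m).$$
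In our algorithm the prediction changes rarely, and the correction $F(z)-m$ is estimated from two leaves of the game tree.

Running time counts arithmetic operations on real numbers. Comparisons, elementary functions and uniform random draws have unit cost.

## 3 Game Trees and Sequence Form

A game is a tree with $N$ nodes. Each internal node belongs to Player 1, Player 2 or chance. At each leaf $h$, Player 1 pays $u_h\in[-1,1]$ to Player 2. Each player's nodes are partitioned into information sets.

A *sequence* of a player is either that player's empty sequence $\emptyset$, or a pair $ja$ consisting of an information set and an action. The two players have $n\le N+1$ sequences in total. We write $\sigma$ for a sequence of Player 1, $\tau$ for one of Player 2, and $s$ for either. For a node $h$, let $\sigma(h)$ and $\tau(h)$ be the players' last sequences on the path to $h$, and let $c_h$ be the product of the chance probabilities on that path. Perfect recall means that all nodes of an information set $j$ have the same last sequence $p_j$ of the acting player.

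The strategy space of Player 1 is the *treeplex*
$$\mathcal X=\Big\{x\ge0:\ x_\emptyset=1,\ \ \sum\nolimits_a x_{ja}=x_{p_j}\ \text{for every information set }j\text{ of Player 1}\Big\},$$
and $\mathcal Y$ is defined likewise (von Stengel, 1996). Under $(x,y)$, node $h$ is reached with probability $c_hx_{\sigma(h)}y_{\tau(h)}$. Let $A_{\sigma\tau}$ and $C_{\sigma\tau}$ be the sums of $c_hu_h$ and of $c_h$, respectively, over the leaves with sequences $(\sigma,\tau)$. The expected payment is $x^\top Ay$, and
$$|A_{\sigma\tau}|\le C_{\sigma\tau},\qquad x^\top Cy=1\quad\text{for all }(x,y)\in\mathcal Z. \tag{2}$$
Both $F(z)$ and $\operatorname{gap}(z)$ can be computed in time $O(N)$.

For the upper bound we assume that $N\ge3$ and that every internal node has two children. To arrange this, suppress nodes with one child, and replace larger choices by chains of binary choices, identically throughout each information set. This preserves perfect recall and at most doubles $N$ and $n$. Strategies translate back with the same gap. The depth may grow, but it will play no role.

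**Lemma 1.** *After $O(N)$ preprocessing, a leaf can be drawn from the distribution of play under any $(x,y)\in\mathcal Z$ using $O(\log^2N)$ operations and coordinate queries to $x$ and $y$.*

Proofs are given in the appendices.

## 4 Coupled Distance-Generating Functions

### 4.1 The Weights

Let $n_s$ be the number of sequences of the same player at or below $s$. The *balanced* profile $z^\circ=(x^\circ,y^\circ)$ plays action $a$ at information set $j$ with probability proportional to $n_{ja}$. Define the *coupled weights*
$$w_\sigma=\frac1{n\,x^\circ_\sigma}+(Cy^\circ)_\sigma,\qquad w_\tau=\frac1{n\,y^\circ_\tau}+(C^\top x^\circ)_\tau. \tag{3}$$
They determine a norm and a weighted squared Hellinger distance:
$$\|g\|=\sum_s\frac{|g_s|}{w_s},\qquad H(z,z')=\sum_s w_s\big(\sqrt{z_s}-\sqrt{z'_s}\big)^2 .$$

**Lemma 2.** *For all $z,z'\in\mathcal Z$,*
$$\langle w,z\rangle=3,\qquad \|F(z)\|\le2n,\qquad \operatorname{gap}(z)\le\operatorname{gap}(z')+7n\sqrt{H(z,z')}.$$

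### 4.2 Smoothing a Rebalanced Best Response

The conjugate of a dilated entropy is computed by backward induction, with a soft maximum in place of each maximum. In a deep game, a change to one coordinate then propagates along a long path. We therefore rebalance before smoothing.

A *circuit* has inputs $\theta_s$ and two-input gates of type $+$ or $\max$. The *ancestors* of an input are the gates that depend on it. Let $L=6\lceil\log_2n\rceil^2$.

**Lemma 3.** *In time $O(n)$ one can build a circuit with $O(n)$ gates that computes $B(\theta)$, in which every input has at most $L$ ancestors and every input and gate has a path to the output.*

Let $w_v$ be the value of gate $v$ when this circuit is evaluated at $\theta=w$. Replace each maximum gate $v$ by
$$(a,b)\mapsto w_v\log\big(e^{a/w_v}+e^{b/w_v}\big),$$
and let $S(\theta)$ be the output of the resulting circuit. The function $S$ is smooth and convex, and our DGF is its conjugate. Without the rebalancing, this construction would give a weighted dilated entropy.

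**Proposition 1.** *Let $z=\nabla S(\theta)$ and $z'=\nabla S(\theta')$. Then:*

*(a) $z$ belongs to $\mathcal Z$ and has positive coordinates.*

*(b) $B(\theta)\le S(\theta)\le B(\theta)+3L$.*

*(c) For every $g$, $\ S(\theta+g)\le S(\theta)+\sum_s z_sw_s\,(e^{g_s/w_s}-1)$.*

*(d) $2S\big(\tfrac{\theta+\theta'}2\big)\le S(\theta)+S(\theta')-H(z,z')$.*

Part (b) bounds the range of the DGF by $3L$. Parts (c) and (d) take the place of strong convexity.

## 5 Sampled Optimistic Mirror Descent

### 5.1 Estimating the Correction

Let $\hat z=(\hat x,\hat y)$ and $\tilde z=(\tilde x,\tilde y)$ be points of $\mathcal Z$ with positive coordinates. Draw a leaf $h$ from play under
$$x'=\tfrac12(\hat x+x^\circ),\qquad y'=\tfrac12(\hat y+\tilde y),$$
and a leaf $h'$ from play under
$$x''=\tfrac12(\hat x+\tilde x),\qquad y''=\tfrac12(\hat y+y^\circ).$$
Let $(\sigma,\tau)$ and $(\sigma',\tau')$ be the sequences of these two leaves. With $e_s$ denoting a coordinate vector, set
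$$\Delta=u_h\,\frac{\hat y_\tau-\tilde y_\tau}{x'_\sigma y'_\tau}\,e_\sigma\;-\;u_{h'}\,\frac{\hat x_{\sigma'}-\tilde x_{\sigma'}}{x''_{\sigma'}y''_{\tau'}}\,e_{\tau'}. \tag{4}$$

**Lemma 4.** *We have $\mathbb E\Delta=F(\hat z)-F(\tilde z)$, and $|\Delta_s|\le4nw_s$ for all $s$. Moreover,*
$$\mathbb E\sum_s\frac{\hat z_s\Delta_s^2}{w_s}\le8n\,H(\hat z,\tilde z).$$

The last inequality is the reason for the definition (3). Its left side is the second-order term in Proposition 1(c). Its right side is a multiple of what averaging gains in Proposition 1(d).

### 5.2 The Algorithm

For $\epsilon\in(0,1]$, set
$$p=\frac1N,\qquad \eta=\frac1{12\sqrt{nN}},\qquad \mu=\min\Big\{\frac{\epsilon}{6L},\frac p\eta\Big\},\qquad \gamma=\eta\mu,$$
$$\zeta=\Big(\frac{\epsilon}{14n}\Big)^2,\qquad \delta=\frac{\mu\zeta}{800},\qquad T=\Big\lceil\frac7\gamma\log\frac{36L}{\zeta}\Big\rceil .$$

**Algorithm 1.** Start from $\theta=\tilde\theta=0$. Throughout, store the *anchor* $\tilde z=\nabla S(\tilde\theta)$ and its gradient $F(\tilde z)$. Repeat the following $T$ times, then return $\tilde z$.

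1. *Predict.* Set $\vartheta=(\theta-\eta F(\tilde z))/(1+\gamma)$ and $z=\nabla S(\vartheta)$. Let $\hat z\in\mathcal Z$ be any point, determined by the past, with $|\hat z_s-z_s|\le\delta z_s$ for all $s$.
2. With probability $1-p$, *correct.* Draw $\Delta$ as in (4) and set $\theta\leftarrow\vartheta-\frac{\eta}{1-p}\Delta$.
3. Otherwise, *average.* Set both $\theta$ and $\tilde\theta$ to $(\vartheta+\tilde\theta)/2$.

**Theorem 1.** *With probability at least $1/2$, the output of Algorithm 1 has gap at most $\epsilon$. The number of iterations is $T=O\big((N+L\sqrt{Nn}/\epsilon)\log(N/\epsilon)\big)$.*

### 5.3 Local Updates

Averaging steps are rare, and a correction changes only two coordinates. A prediction, however, changes all of them. With $a=-F(\tilde z)/\mu$, it reads $\vartheta-a=(\theta-a)/(1+\gamma)$. If we store $\theta=a+\lambda b$, a prediction only decreases the scalar $\lambda$. The next result shows that the strategy can follow this motion lazily.

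**Proposition 2.** *Let $\delta\in(0,1/2]$. For some integer $k\ge L$ with $k=O(L\log L+\log(1/\delta))$, there is a deterministic data structure that stores $\theta=a+\lambda b$, starting from $\lambda=1$. It represents a point $\hat z\in\mathcal Z$ with $|\hat z_s-\nabla_sS(\theta)|\le\delta\,\nabla_sS(\theta)$ for all $s$. Its costs are:*

- *$O(nk^2)$ to initialize;*
- *$O(Lk)$ to read a coordinate of $\hat z$;*
- *$O(Lk^2)$ to change a coordinate of $b$;*
- *amortized $O\big((1+\|\theta'-\theta\|)Lk^2\big)$ to decrease $\lambda$ to a positive value, where $\theta'$ is the new vector.*

In Algorithm 1, each prediction moves $\theta$ by at most $4$ in this norm. This leads to our main result.

**Theorem 2.** *There is a randomized algorithm that, given $\epsilon\in(0,1]$ and a two-player zero-sum EFG with perfect recall, $N$ nodes, $n$ sequences and payoffs in $[-1,1]$, returns an explicit profile with gap at most $\epsilon$ in expected time*
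$$O\Big(\Big(N+\frac{\sqrt{Nn}}{\epsilon}\Big)\log^{10}\frac N\epsilon\Big).$$

Games of depth three already include $\ell_\infty$ regression, for which Sherman (2017) gave a deterministic $\tilde O(\operatorname{nnz}/\epsilon)$ algorithm.

**Corollary 1.** *Let $M\in\mathbb R^{m\times d}$ have no zero row or column, and let every row of $[M\ \ b]$ have $\ell_1$ norm at most $1$. Then $\|Mx-b\|_\infty$ can be minimized over $[-1,1]^d$ to additive error $\epsilon$ in expected time $\tilde O\big(\operatorname{nnz}(M)+\sqrt{\operatorname{nnz}(M)(m+d)}/\epsilon\big)$.*

## 6 A Lower Bound for Gradient Methods

A *gradient method* knows the tree, the information sets and the chance probabilities. It learns about the payoffs only by choosing points $z$ and receiving the exact vectors $F(z)$. It may be adaptive and randomized, and it may compute without limit between queries.

Counterfactual values are determined by a player's own strategy and gradient. The class therefore contains CFR, CFR$^+$ and their predictive and discounted variants. It also contains mirror prox, the excessive gap technique and optimistic mirror descent, with any DGF that does not depend on the payoffs.

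**Theorem 3.** *There is a constant $c>0$ such that, for infinitely many $N$, there is a perfect-recall game tree with $N$ nodes and depth $O(\log N)$ with the following property. Any gradient method that, for all payoffs in $[-1,1]$, returns a profile with gap at most $1/4$ with probability at least $3/4$ makes at least $N^{c/\log\log N}$ queries in the worst case.*

In particular, no gradient method has an error bound of the form $\operatorname{poly}(D,\log N)/T^{\alpha}$, for any $\alpha>0$. Algorithm 1 avoids this bound because it also reads individual leaves.

## 7 Conclusions

We showed that every zero-sum EFG with perfect recall can be solved to accuracy $\epsilon$ in time $\tilde O(N+\sqrt{Nn}/\epsilon)$, whatever its depth. We also showed that methods restricted to gradients need a nearly polynomial number of them.

Our results are theoretical. We have not optimized the logarithmic factors, analyzed finite-precision arithmetic or run experiments. Three questions remain open: whether time $\tilde O(N/\epsilon)$ is achievable deterministically, whether the lower bound can be raised to $N^{\Omega(1)}$, and whether coupled weights have an analogue for three or more players.

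## References

- Alacaoglu, A. and Malitsky, Y. Stochastic variance reduction for variational inequality methods. *COLT*, 2022.
- Bai, Y., Jin, C., Mei, S., and Yu, T. Near-optimal learning of extensive-form games with imperfect information. *ICML*, 2022.
- Bowling, M., Burch, N., Johanson, M., and Tammelin, O. Heads-up limit hold'em poker is solved. *Science*, 2015.
- Brent, R. The parallel evaluation of general arithmetic expressions. *Journal of the ACM*, 1974.
- Brown, N. and Sandholm, T. Superhuman AI for heads-up no-limit poker: Libratus beats top professionals. *Science*, 2018.
- Carmon, Y., Jin, Y., Sidford, A., and Tian, K. Variance reduction for matrix games. *NeurIPS*, 2019.
- Carmon, Y., Jin, Y., Sidford, A., and Tian, K. Coordinate methods for matrix games. *FOCS*, 2020.
- Chakrabarti, D., Diakonikolas, J., and Kroer, C. Block-coordinate methods and restarting for solving extensive-form games. *NeurIPS*, 2023.
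- Fan, Z., Kroer, C., and Farina, G. On the optimality of dilated entropy and lower bounds for online learning in extensive-form games. *NeurIPS*, 2024.
- Farina, G., Kroer, C., and Sandholm, T. Optimistic regret minimization for extensive-form games via dilated distance-generating functions. *NeurIPS*, 2019.
- Farina, G., Kroer, C., and Sandholm, T. Stochastic regret minimization in extensive-form games. *ICML*, 2020.
- Farina, G., Kroer, C., and Sandholm, T. Better regularization for sequential decision spaces: Fast convergence rates for Nash, correlated, and team equilibria. *EC*, 2021.
- Farina, G., Lee, C.-W., Luo, H., and Kroer, C. Kernelized multiplicative weights for 0/1-polyhedral games. *ICML*, 2022.
- Feige, U. and Kilian, J. Making games short. *STOC*, 1997.
- Fiegel, C., Ménard, P., Kozuno, T., Munos, R., Perchet, V., and Valko, M. Adapting to game trees in zero-sum imperfect information games. *ICML*, 2023.
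- Hoda, S., Gilpin, A., Peña, J., and Sandholm, T. Smoothing techniques for computing Nash equilibria of sequential games. *Mathematics of Operations Research*, 2010.
- Karmarkar, I., O'Carroll, L., and Sidford, A. Solving matrix games with near-optimal matvec complexity. arXiv:2601.02347, 2026.
- Kroer, C., Waugh, K., Kılınç-Karzan, F., and Sandholm, T. Faster algorithms for extensive-form game solving via improved smoothing functions. *Mathematical Programming*, 2020.
- Lanctot, M., Waugh, K., Zinkevich, M., and Bowling, M. Monte Carlo sampling for regret minimization in extensive games. *NIPS*, 2009.
- Liu, M., Ozdaglar, A., Yu, T., and Zhang, K. The power of regularization in solving extensive-form games. *ICLR*, 2023.
- Mao, X., Yang, G., and Zhang, J. Gadgetless lifting beats round elimination: Improved lower bounds for pointer chasing. *ITCS*, 2025. arXiv:2411.10996.
- Miller, G. and Reif, J. Parallel tree contraction and its application. *FOCS*, 1985.
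- Nisan, N. and Wigderson, A. Rounds in communication complexity revisited. *SIAM Journal on Computing*, 1993.
- Rakhlin, A. and Sridharan, K. Optimization, learning, and games with predictable sequences. *NIPS*, 2013.
- Schmid, M., Burch, N., Lanctot, M., Moravčík, M., Kadlec, R., and Bowling, M. Variance reduction in Monte Carlo counterfactual regret minimization (VR-MCCFR) for extensive form games using baselines. *AAAI*, 2019.
- Sherman, J. Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow. *STOC*, 2017.
- Sidford, A. and Tian, K. Coordinate methods for accelerating $\ell_\infty$ regression and faster approximate maximum flow. *FOCS*, 2018.
- Simchowitz, M., El Alaoui, A., and Recht, B. Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. *STOC*, 2018.
- Soleymani, A., Fan, Z., Ratliff, L., Jaillet, P., and Farina, G. Tropical Gaussian anticoncentration: Optimal instance-dependent bounds for online learning in extensive-form games. arXiv:2611.11877, 2026.
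- Tammelin, O., Burch, N., Johanson, M., and Bowling, M. Solving heads-up limit Texas hold'em. *IJCAI*, 2015.
- Trefethen, L. N. *Approximation Theory and Approximation Practice*. SIAM, 2013.
- von Stengel, B. Efficient computation of behavior strategies. *Games and Economic Behavior*, 1996.
- Zinkevich, M., Bowling, M., Johanson, M., and Piccione, C. Regret minimization in games with incomplete information. *NIPS*, 2007.

## A Proofs: Game Trees and Distance-Generating Functions

We use the standard heavy-path decomposition of a binary tree. At each internal node, call the child with more leaves below it *heavy*, breaking ties arbitrarily, and call the other child *light*. The edges to heavy children partition the nodes into *heavy paths*, each ending at a leaf. If the tree has $m$ leaves, a path from the root meets at most $1+\log_2m$ heavy paths.

**Proof of Lemma 1.** The probability $\pi(h)$ of reaching a node $h$ takes two coordinate queries. Suppose play has reached the top of a heavy path $h_0,\dots,h_m$. Along this path $\pi$ is nonincreasing. Draw $U$ uniformly from $(0,\pi(h_0)]$, and find by binary search the last $i$ with $\pi(h_i)\ge U$. If $i=m$, return $h_m$. Otherwise continue from the light child of $h_i$. That child has reach probability $\pi(h_i)-\pi(h_{i+1})$, so it is chosen with the correct conditional probability. At most $1+\log_2N$ binary searches are needed. ∎

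**Proof of Lemma 2.** We first show, by induction from the bottom, that every $x\in\mathcal X$ satisfies
$$\sum_{\sigma'\text{ at or below }\sigma}\frac{x_{\sigma'}}{x^\circ_{\sigma'}}=n_\sigma\frac{x_\sigma}{x^\circ_\sigma}.$$
Let $j$ be an information set with $p_j=\sigma$, and put $n_j=\sum_an_{ja}$. Since $x^\circ_{ja}=x^\circ_\sigma n_{ja}/n_j$, the sequences at or below $j$ contribute
$$\sum_an_{ja}\frac{x_{ja}}{x^\circ_{ja}}=n_j\frac{x_\sigma}{x^\circ_\sigma}.$$
The claim follows from $n_\sigma=1+\sum_{j:p_j=\sigma}n_j$. The same holds for Player 2. Applying it at both empty sequences gives $\sum_sz_s/z_s^\circ=n$. By (2),
$$\langle w,z\rangle=1+x^\top Cy^\circ+x^{\circ\top}Cy=3.$$

Next, $1/w_s\le nz^\circ_s$, so $\|F(z)\|\le n\,(x^{\circ\top}Cy+x^\top Cy^\circ)=2n$.

In particular, $|F_s(z'')|\le2nw_s$ for every $z''\in\mathcal Z$. By the last expression in (1) and Cauchy–Schwarz,
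$$\operatorname{gap}(z)-\operatorname{gap}(z')\le2n\sum_sw_s|z_s-z'_s|\le2n\sqrt{H(z,z')}\,\Big(\sum_sw_s\big(\sqrt{z_s}+\sqrt{z'_s}\big)^2\Big)^{1/2}.$$
The last sum is at most $2\langle w,z+z'\rangle=12$, and $2\sqrt{12}<7$. ∎

**Proof of Lemma 3.** Backward induction gives
$$V_s=\theta_s+\sum_{j:\,p_j=s}\max(V_{j0},V_{j1}),$$
and $B(\theta)$ is the sum of the values of the two empty sequences. Splitting the sums gives a binary formula in which each of the $n$ inputs occurs once.

Consider the heavy path from the root of this formula. Let $f_1,\dots,f_m$ be the subformulas at its light children, from the top down, and let $f_{m+1}$ be its leaf. Build circuits for $f_1,\dots,f_m$ recursively.

Represent the map $t\mapsto\max(a,b+t)$ by the pair $(a,b)$. As a function of its heavy child, the $i$th gate of the path is $(f_i,0)$ if it is a maximum and $(-\infty,f_i)$ if it is a sum. The leaf is the constant map $(f_{m+1},-\infty)$. Composition is given by the associative operation
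$$(a,b)\circ(a',b')=\big(\max(a,b+a'),\ b+b'\big),$$
which takes three gates. Compose the $m+1$ pairs along a balanced binary tree. The first component of the result is the value of the formula.

This uses three gates for each gate of the formula. Each heavy path above an input gives it at most $3\lceil\log_2n\rceil$ ancestors, so it has at most $L$ in total.

Finally, remove the constants using $0+t=t$, $-\infty+t=-\infty$ and $\max(-\infty,t)=t$. The constant $0$ occurs only as a second component, so it never enters a maximum. Delete the gates that have no path to the output. Every input keeps such a path, because $B$ depends on all its coordinates. ∎

**Proof of Proposition 1.** Let $B_v$ and $S_v$ be the functions computed at $v$ before and after smoothing. Let $v',v''$ be the two arguments of gate $v$. Then $w_v=w_{v'}+w_{v''}$ at a sum and $w_v=\max(w_{v'},w_{v''})$ at a maximum. Every gate has height at most $L$.

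(a) Let $\beta$ assign to each maximum gate a probability distribution over its two arguments. Replacing each maximum by the corresponding average gives a linear function $\theta\mapsto\langle\theta,z(\beta)\rangle$. This function is at most $B(\theta)$ for every $\theta$. Since $\mathcal Z$ is closed and convex,
$$z(\beta)\in\mathcal Z\quad\text{for every }\beta. \tag{5}$$
The coordinate $z(\beta)_s$ is the sum, over paths from input $s$ to the output, of the product of the probabilities on the path. By the chain rule, $\nabla S(\theta)=z(\beta)$, where gate $v$ gives $v'$ the probability
$$\beta_v=\frac{1}{1+\exp\big((S_{v''}(\theta)-S_{v'}(\theta))/w_v\big)}\in(0,1). \tag{6}$$
This proves (a).

(b) A soft maximum exceeds the maximum by an amount in $[0,w_v\log2]$. By induction, $B_v\le S_v\le B_v+\operatorname{height}(v)\,w_v$. At the output, $w_v=B(w)=3$ by Lemma 2.

(c) For $\omega>0$, let $\psi(t,\omega)=\omega(e^{t/\omega}-1)$. This function is at least $t$ and is nonincreasing in $\omega$. It is jointly convex and positively homogeneous, hence subadditive. Let $t_v=S_v(\theta+g)-S_v(\theta)$. At a sum,
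$$\psi(t_v,w_v)\le\psi(t_{v'},w_{v'})+\psi(t_{v''},w_{v''}).$$
At a soft maximum, $e^{t_v/w_v}=\beta_ve^{t_{v'}/w_v}+(1-\beta_v)e^{t_{v''}/w_v}$. Since $w_v\ge w_{v'},w_{v''}$, this gives
$$\psi(t_v,w_v)\le\beta_v\psi(t_{v'},w_{v'})+(1-\beta_v)\psi(t_{v''},w_{v''}).$$
By induction, $\psi(t_v,w_v)\le\sum_s\nabla_sS_v(\theta)\,\psi(g_s,w_s)$ at every gate. Apply this at the output and use $t\le\psi(t,\omega)$.

(d) Put $g_s=\frac{w_s}2\log(z'_s/z_s)$. Convexity and (c) give
$$2S\big(\tfrac{\theta+\theta'}2\big)\le S(\theta+g)+S(\theta'-g)\le S(\theta)+S(\theta')+\sum_sw_s\big(2\sqrt{z_sz'_s}-z_s-z'_s\big).$$
The last sum equals $-H(z,z')$. ∎

## B Proofs: Sampled Optimistic Mirror Descent

**Proof of Lemma 4.** We treat the first term of (4); the second is symmetric. Leaf $h$ is drawn with probability $c_hx'_\sigma y'_\tau$, so this term has mean $A(\hat y-\tilde y)$. We have $|\hat y_\tau-\tilde y_\tau|\le2y'_\tau$ and $1/x'_\sigma\le2/x^\circ_\sigma\le2nw_\sigma$. Hence $|\Delta_\sigma|\le4nw_\sigma$.

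For the second moment we use three inequalities:
$$\hat x_\sigma\le2x'_\sigma,\qquad \frac1{w_\sigma}\le nx^\circ_\sigma,\qquad (\hat y_\tau-\tilde y_\tau)^2\le4y'_\tau\big(\sqrt{\hat y_\tau}-\sqrt{\tilde y_\tau}\big)^2.$$
They give
$$\mathbb E\sum_\sigma\frac{\hat x_\sigma\Delta_\sigma^2}{w_\sigma}\le\sum_{\sigma,\tau}C_{\sigma\tau}\frac{\hat x_\sigma}{x'_\sigma w_\sigma}\cdot\frac{(\hat y_\tau-\tilde y_\tau)^2}{y'_\tau}\le8n\sum_\tau(C^\top x^\circ)_\tau\big(\sqrt{\hat y_\tau}-\sqrt{\tilde y_\tau}\big)^2.$$
By (3), $(C^\top x^\circ)_\tau\le w_\tau$. Adding the symmetric bound completes the proof. ∎

**Proof of Theorem 1.** The bound on $T$ follows from $1/\gamma=\max\{72L\sqrt{nN}/\epsilon,\ N\}$. The parameters also satisfy
$$\gamma\le p\le\tfrac13,\qquad \eta n\le\tfrac18,\qquad 128\eta^2n\le p,\qquad \delta\le\tfrac12. \tag{7}$$

*Step 1: a regularized equilibrium.* By Brouwer's theorem, the map $z\mapsto\nabla S(-F(z)/\mu)$ has a fixed point $z^*\in\mathcal Z$. Put $\theta^*=-F(z^*)/\mu$ and
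$$\Phi(\theta)=S(\theta)-S(\theta^*)-\langle z^*,\theta-\theta^*\rangle\ge0.$$
By skew-symmetry, $\langle\theta^*,z^*\rangle=0$. Proposition 1(b) and convexity then give
$$0\le B(\theta^*)\le S(\theta^*)\le S(0)\le3L.$$
Hence $\Phi(0)\le3L$, and $\operatorname{gap}(z^*)=\mu B(\theta^*)\le\epsilon/2$.

Since $\Phi-S$ is affine, Proposition 1(d) also holds with $\Phi$ in place of $S$. Taking $\theta'=\theta^*$ there shows that $H(\nabla S(\theta),z^*)\le\Phi(\theta)$. By Lemma 2,
$$\Phi(\tilde\theta)\le\zeta\quad\Longrightarrow\quad\operatorname{gap}(\tilde z)\le\epsilon. \tag{8}$$

Now fix an iteration and condition on the past. Abbreviate
$$\phi=\Phi(\vartheta),\qquad\tilde\phi=\Phi(\tilde\theta),\qquad H=H(z,\tilde z),\qquad G=\langle F(z)-F(\tilde z),\,z-z^*\rangle .$$

*Step 2: the prediction.* We have $\theta-\vartheta=\gamma(\vartheta-\theta^*)+\eta(F(\tilde z)-F(z^*))$ and $\nabla\Phi(\vartheta)=z-z^*$. Convexity gives $\langle\vartheta-\theta^*,z-z^*\rangle\ge\phi$. Skew-symmetry gives $\langle F(z)-F(z^*),z-z^*\rangle=0$. Therefore
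$$\Phi(\theta)\ge\phi+\langle\theta-\vartheta,\,z-z^*\rangle\ge(1+\gamma)\phi-\eta G. \tag{9}$$

*Step 3: the correction.* Let $\eta'=\eta/(1-p)\le2\eta$. By Lemma 4 and (7), $\eta'|\Delta_s|\le w_s$. Proposition 1(c) and the inequality $e^r-1\le r+r^2$ for $|r|\le1$ give, for either sign,
$$\Phi(\vartheta\pm\eta'\Delta)\le\phi\pm\eta'\langle\Delta,z-z^*\rangle+\eta'^2\sum_s\frac{z_s\Delta_s^2}{w_s}.$$

By (2), $|\langle F(\hat z)-F(z),z'\rangle|\le2\delta$ for every $z'\in\mathcal Z$. So $\mathbb E\langle\Delta,z-z^*\rangle$ is within $4\delta$ of $G$. Also, $z\le2\hat z$ and $H(z,\hat z)\le3\delta^2$, so Lemma 4 gives
$$\mathbb E\sum_s\frac{z_s\Delta_s^2}{w_s}\le16n\,H(\hat z,\tilde z)\le32nH+96n\delta^2.$$
Put $R=64\eta^2nH+16\eta\delta$. Using $(1-p)\eta'^2\le2\eta^2$ and (7), we obtain
$$(1-p)\,\mathbb E\,\Phi(\vartheta\pm\eta'\Delta)\le(1-p)\phi\pm\eta G+R.$$

Let $Q=(1-p)\,\mathbb E\,\Phi(\vartheta-\eta'\Delta)$. The inequality with the minus sign, together with (9), gives
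$$Q\le\Phi(\theta)-(p+\gamma)\phi+R. \tag{10}$$
Adding the inequalities for the two signs and using $\Phi\ge0$ gives
$$Q\le2\phi+2R. \tag{11}$$

*Step 4: contraction.* Define
$$\Psi=\Phi(\theta)+(1+\gamma/p)\,\Phi(\tilde\theta),$$
and let $\Psi^+$ be its value after the iteration. By Proposition 1(d), $2\Phi((\vartheta+\tilde\theta)/2)\le\phi+\tilde\phi-H$. Hence
$$\mathbb E\Psi^+\le Q+(1-p)(1+\gamma/p)\tilde\phi+(p+\gamma/2)(\phi+\tilde\phi-H).$$
Substituting (10) and (11) in turn yields
$$\mathbb E\Psi^+\le\Psi-\tfrac\gamma2(\phi+\tilde\phi)+R-pH,\qquad\quad \mathbb E\Psi^+\le3(\phi+\tilde\phi)+2R.$$
Add $\gamma/6$ times the second inequality to the first. Since $128\eta^2n\le p$,
$$(1+\gamma/6)\,\mathbb E\Psi^+\le\Psi+2R-pH\le\Psi+32\eta\delta.$$

Initially $\Psi\le9L$, and $\log(1+\gamma/6)\ge\gamma/7$. After $T$ iterations, therefore,
$$\mathbb E\,\Phi(\tilde\theta)\le\mathbb E\Psi\le9Le^{-\gamma T/7}+\frac{192\,\delta}{\mu}\le\frac\zeta2.$$
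Markov's inequality and (8) complete the proof. ∎

## C Proofs: Local Updates

We use two standard facts about interpolation at the $k+1$ Chebyshev points of an interval (Trefethen, 2013, Chapters 5 and 15). The interpolation operator has supremum norm $\Lambda\le1+\log(k+1)$. The interpolant can be evaluated from its values at these points in $O(k)$ operations.

**Proof of Proposition 2.**

*Stored data.* Each input $s$ stores the polynomial $P_s(t)=a_s+tb_s$ and an interval $I_s$. To *touch* $s$ is to set, for the current value of $\lambda$,
$$I_s=[\lambda-\ell_s,\ \lambda],\qquad\ell_s=\min\{1,\ w_s/|b_s|\},$$
with $\ell_s=1$ if $b_s=0$. We touch $s$ at initialization and whenever $b_s$ changes. We also touch it whenever it *expires*, meaning that $\lambda$ reaches or passes the left end of $I_s$. A priority queue detects expirations.

Each gate $v$ stores the interval $I_v=I_{v'}\cap I_{v''}$, which has positive length and contains $\lambda$. It also stores a polynomial $P_v$ of degree at most $k$. This is the Chebyshev interpolant on $I_v$ of the function obtained by applying the smoothed gate to $P_{v'}$ and $P_{v''}$. After touching a set of inputs, we recompute their ancestors in topological order.

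The represented point is $\hat z=z(\hat\beta)$, where $\hat\beta$ is defined by (6) with $P_{v'}(\lambda),P_{v''}(\lambda)$ in place of the exact values. By (5), $\hat z\in\mathcal Z$.

*Costs.* Computing one gate takes $O(k^2)$ operations. So initialization costs $O(nk^2)$, and each touch costs $O(Lk^2)$. A coordinate $\hat z_s$ is obtained by a backward pass over the ancestors of $s$, in time $O(Lk)$.

Since $0<\lambda\le1$, an input can expire only if $\ell_s<1$. In that case, decreases of $\lambda$ have moved $\theta_s$ by at least $w_s$ since it was last touched. The number of expirations is therefore at most the sum of $\|\theta'-\theta\|$ over all decreases. This gives the amortized bound.

*Approximating one gate.* Let $f_v(t)=S_v(a+tb)$. Fix a gate $v$, and let $\ell$ be the length of $I_v$. We claim that for every input or gate $q$ at or below $v$, the function $f_q$ extends holomorphically to the strip $|\operatorname{Im}t|<\ell$, and that $|\operatorname{Im}f_q|\le w_q$ there.

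For an input $s$, this holds because $\ell|b_s|\le w_s$. It is preserved at sums, because the weights add. At a soft maximum $q$, both exponentials lie in the sector $\{re^{i\alpha}:r>0,\ |\alpha|\le1\}$. So does their sum, whose principal logarithm is therefore holomorphic with imaginary part in $[-1,1]$. This proves the claim.

Expand $f_v(t)=\sum_jc_j(t-t_0)^j$ about the midpoint $t_0$ of $I_v$. For $j\ge1$ and $\rho<\ell$, the $j$th Fourier coefficient of $\operatorname{Im}f_v$ on the circle $|t-t_0|=\rho$ is $c_j\rho^j/(2i)$. Letting $\rho\uparrow\ell$ gives $|c_j|\ell^j\le2w_v$.

On $I_v$ we have $|t-t_0|\le\ell/2$, so the Taylor polynomial of degree $k$ has error at most $2^{1-k}w_v$. Interpolation reproduces this polynomial. Hence the Chebyshev interpolant of $f_v$ has error at most $(1+\Lambda)2^{1-k}w_v$.

*Accumulated error.* Let $\varepsilon_v=\sup_{I_v}|P_v-f_v|/w_v$, which is zero at inputs. Applying gate $v$ to $P_{v'},P_{v''}$ instead of $f_{v'},f_{v''}$ changes its value by at most $w_v\max(\varepsilon_{v'},\varepsilon_{v''})$. At sums this holds because the weights add. At soft maxima it holds because they are $1$-Lipschitz in the maximum norm. Therefore
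$$\varepsilon_v\le\Lambda\max(\varepsilon_{v'},\varepsilon_{v''})+(1+\Lambda)2^{1-k}.$$
Induction on the height gives $\varepsilon_v\le(2+2\Lambda)^L2^{1-k}$. This is at most $\delta/(4L)$ for a suitable $k=O(L\log L+\log(1/\delta))$.

The function $r\mapsto\log(1+e^r)$ is $1$-Lipschitz. So at each maximum gate, both probabilities in $\hat\beta$ are within a factor $e^{\pm\delta/(2L)}$ of their exact values. A path contains at most $L$ gates, so $\hat z_s/\nabla_sS(\theta)$ lies in $[e^{-\delta/2},e^{\delta/2}]\subseteq[1-\delta,1+\delta]$. ∎

**Proof of Theorem 2.** We first show that $\|\theta\|$ and $\|\tilde\theta\|$ never exceed $W=26n/\mu$. Suppose this holds at the start of an iteration. By Lemma 2,
$$\|\vartheta\|\le\frac{W+2\eta n}{1+\gamma}=W-\frac{24\eta n}{1+\gamma}\le W-16\eta n.$$
By Lemma 4, a correction has norm at most $2\eta\cdot8n$, so it preserves the bound. Averaging preserves it as well. Consequently, every prediction satisfies
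$$\|\theta-\vartheta\|=\|\gamma\vartheta+\eta F(\tilde z)\|\le28\eta n\le4.$$

Now run Algorithm 1 with the data structure of Proposition 2. The balanced profile, the weights and the circuit take time $O(N)$ to compute. The other costs are as follows.

- At the start and after each averaging step, compute $\tilde\theta$ explicitly. Compute $\tilde z$ by a forward and a backward pass over the circuit, and then compute $F(\tilde z)$. Initialize the data structure with $a=-F(\tilde z)/\mu$ and $b=\theta-a$. This takes $O(Nk^2)$ operations and occurs $1+T/N$ times in expectation.
- A prediction divides $\lambda$ by $1+\gamma$, at amortized cost $O(Lk^2)$.
- A correction draws two leaves, which costs $O(Lk\log^2N)$ by Lemma 1. It then changes two coordinates of $b$, which costs $O(Lk^2)$.

Since $\log(1/\delta)=O(\log(N/\epsilon))$, the expected total is $O(T\log^7(N/\epsilon))$. By Theorem 1, this is within the stated bound.

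Finally, compute the gap of the output in time $O(N)$, and start again if it exceeds $\epsilon$. By Theorem 1, the expected number of runs is at most two. ∎

**Proof of Corollary 1.** Player 2 picks a row $i$ and a sign $\alpha$. With probability $|M_{ij}|$, chance picks column $j$. Player 1 then sees only $j$, picks a sign $\alpha'$, and pays $\alpha\alpha'\operatorname{sign}(M_{ij})$. With probability $|b_i|$, the game instead ends with payment $-\alpha\operatorname{sign}(b_i)$. With the remaining probability it ends with payment $0$.

If $x_j$ is the mean of Player 1's sign at $j$, the expected payment is $\alpha(Mx-b)_i$. The game has $N=O(\operatorname{nnz}(M))$ and $n=O(m+d)$, so Theorem 2 applies. ∎

## D Proofs: The Lower Bound

In *pointer chasing*, Alice holds $f_A:[M]\to[M]$ and Bob holds $f_B:[M]\to[M]$. Set $s_0=1$. Let $s_t=f_t(s_{t-1})$, where $f_t=f_A$ for odd $t$ and $f_t=f_B$ for even $t$. We use the following bound, which sharpens one of Nisan & Wigderson (1993).

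**Theorem 4** (Mao, Yang & Zhang, 2025). *Every public-coin protocol with at most $k-1$ messages, in which Alice speaks first, that computes the parity of $s_k$ with error at most $1/3$ communicates $\Omega(M/k+k)$ bits.*

We build a game whose value reveals this parity, but which has far fewer than $M$ sequences. The binary search with private lines follows Feige & Kilian (1997). To keep the number of sequences small, we draw the lines only once and have each player name only half of a pointer.

### D.1 The Game

Let $m$ be large, and let $\mathbb F$ be a field whose order $q$ is a power of two in $[4m^2,8m^2)$. Put $r=\lfloor m^2/100\rfloor$ and $k=2^r$.

Let $\mathcal P$ be the set of $K=q^{m^2}$ bilinear forms on $\mathbb F^m\times\mathbb F^m$, viewed as polynomials of degree at most $2$ on $\mathbb F^{2m}$. Take $M=K^2$ and identify $[M]$ with $\mathcal P\times\mathcal P$. For a pointer $s$ and an affine map $\ell:\mathbb F\to\mathbb F^{2m}$, the restriction $s\circ\ell$ is a pair of univariate polynomials of degree at most $2$. We call any such pair a *report*. There are $q^6$ reports.

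Play proceeds as follows. Both players remember everything they have seen and done.

1. Chance draws $o,d_1,d_2\in\mathbb F^{2m}$ and $\alpha_1,\alpha_2\in\mathbb F$, uniformly and independently. Player $i$ is told only the map $\ell_i(\xi)=o+(\xi-\alpha_i)d_i$. Set $t_-=0$, $t_+=k$ and $\rho_i^0=s_0\circ\ell_i$.
2. The following is repeated $r$ times. Let $t=(t_-+t_+)/2$. Each player $i$ privately chooses a report $\rho_i^t$. Both are told whether $\rho_1^t(\alpha_1)=\rho_2^t(\alpha_2)$. If so, set $t_-=t$. Otherwise set $t_+=t$.
3. Now $t_+=t_-+1$. Player 1 privately names $a\in\mathcal P$, and Player 2 privately names $b\in\mathcal P$. Put $s'=f_{t_+}(a,b)$.

The first applicable rule determines the winner.

- If $a\circ\ell_2$ differs from the first component of $\rho_2^{t_-}$, Player 2 wins.
- If $b\circ\ell_1$ differs from the second component of $\rho_1^{t_-}$, Player 1 wins.
- If $t_+=k$, Player 1 wins exactly when $s'$ is odd.
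- If $t_+<k$, Player 1 wins exactly when $s'\circ\ell_1=\rho_1^{t_+}$.

The tree, the information sets and the chance probabilities do not depend on $f_A,f_B$. The depth is $O(r)$. Each player has at most $(r+2)\,q^{4m}(2q^6)^rK$ sequences, and there are $q^{6m+2+12r}K^2$ leaves. For large $m$, therefore,
$$n\le K^{1.1},\qquad K^2\le N\le K^3,\qquad k\le K^{0.01},\qquad k=N^{\Theta(1/\log\log N)}. \tag{12}$$

A player is *truthful* if they always report $s_t\circ\ell_i$ and finally name their component of $s_{t_-}$.

**Lemma 5.** *If $s_k$ is odd, a truthful Player 1 wins with probability at least $0.99$ against every strategy. If $s_k$ is even, the same holds for a truthful Player 2.*

*Proof.* Let $i$ be the truthful player, and fix a pure strategy of the other player $j$. Define an *ideal run* in which $j$ receives $\ell_j$ and is told that the reports agree exactly when $j$'s report is truthful. All of $j$'s moves in this run are functions of $\ell_j$.

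Conditional on $\ell_j$, the element $\alpha_j$ is uniform in $\mathbb F$. So each false report in the ideal run agrees with the truthful report at $\alpha_j$ with probability at most $2/q$.

Conditional on $\ell_j$, the point $\ell_i(\alpha_i+1)=o+d_i$ is uniform in $\mathbb F^{2m}$. So if $j$ names a false form in the ideal run, it agrees with the true form at this point with probability at most $2/q$, by the Schwartz–Zippel lemma.

With probability at least $1-2(r+1)/q\ge0.99$, none of these coincidences occurs. Assume this. A truthful report of either player takes the value $s_t(o)$ at that player's secret parameter. By induction, the real run is then the ideal run. In particular, both reports at $t_-$ are truthful.

Player $i$'s form therefore passes its test, and $j$ loses if $j$'s form is false. Otherwise $s'=s_{t_+}$. If $t_+=k$, player $i$ wins by the assumption on parity. If $t_+<k$, then $i$'s report at $t_+$ is truthful and $j$'s is not, so the last rule again makes $i$ the winner. ∎

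### D.2 From Gradients to Communication

**Proof of Theorem 3.** Suppose a gradient method for this tree meets the stated guarantee with at most $k/4-1$ queries. We derive a contradiction for large $m$. By (12), this proves the theorem.

Let $u^0_h=-1/2$ at leaves won by Player 1 and $u^0_h=1/2$ at the others. The payoff at a leaf depends only on $f_A$ if $t_+$ is odd, and only on $f_B$ if $t_+$ is even. Thus $u^0=u^A+u^B$, where Alice knows $u^A$, Bob knows $u^B$, and the two vectors have disjoint supports.

Run the method on the payoffs $u=u^0+g/N$, where $g$ is a standard Gaussian vector. Stop it if it exceeds its query budget. With probability $1-o(1)$, we have $\|u-u^0\|_\infty\le0.01$. On this event the payoffs lie in $[-1,1]$. By Lemma 5, the value of the game is then at most $-0.48$ if $s_k$ is odd, and at least $0.48$ if $s_k$ is even.

If the output $(x,y)$ has gap at most $1/4$, then $x^\top Ay$ is within $1/4$ of the value. One more query reveals $x^\top Ay$. So $k/4$ queries determine the parity with probability at least $3/4-o(1)$.

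It remains to simulate these queries with little communication. Make the method's randomness public. Each query asks for $n$ linear functions of $u$ whose coefficients are known to both parties. We orthogonalize them, as is usual in matrix–vector lower bounds (e.g., Simchowitz et al., 2018). By Gram–Schmidt, the interaction is equivalent to adaptively choosing at most $nk$ orthonormal vectors $v_1,v_2,\dots$ and receiving
$$\langle v_i,u\rangle=\langle v_i,u^A\rangle+\langle v_i,u^B\rangle+\langle v_i,g\rangle/N.$$
All the vectors belonging to one query are determined before that query is answered. For fixed $f_A,f_B$, rotation invariance shows that $\langle v_i,g\rangle$ is a standard Gaussian conditional on the earlier answers.

To simulate a query, Alice sends her inner products and then Bob sends his, each rounded to the nearest multiple of $N^{-4}$. These numbers have magnitude at most $\sqrt N$, so each takes $O(\log N)$ bits. For each $v_i$, both parties add the two rounded numbers and a fresh public Gaussian of standard deviation $1/N$.

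Given the past, a simulated answer and a true answer are Gaussians of standard deviation $1/N$ whose means differ by at most $N^{-4}$. Their total variation distance is at most $N^{-3}$. The two complete interactions are therefore within total variation distance $nkN^{-3}=o(1)$.

The resulting protocol has at most $k/2$ messages and error at most $1/3$. By (12), it communicates $O(kn\log N)=O(K^{1.2})$ bits. Theorem 4 requires $\Omega(K^2/k)=\Omega(K^{1.99})$ bits, a contradiction. ∎
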